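\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}

\title{Infrared Bounds and Critical Behavior for Random Cluster Models
of Arbitrary Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random cluster model on $\Z^d$, $d\geq 3$, with a real
cluster weight $q\geq 2$ and a summable interaction of any range. We show
that if the interaction is symmetric in one coordinate hyperplane, then the
free measure has no infinite cluster at criticality. No assumption is made
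on the rate of decay. Moreover, whenever the free measure percolates, it
still does so after all long enough bonds are removed and the temperature
is slightly raised. The proof is based on an averaged infrared bound that
does not use reflection positivity. This bound holds for every symmetric
spin system that satisfies the FKG lattice condition and contains a
ferromagnetic pair interaction. The rest of the interaction may be
many-body and of infinite range.
\end{abstract}

\section{Introduction}

\subsection{Background}
The random cluster model includes independent percolation ($q=1$) and
represents the Ising ($q=2$) and Potts ($q=3,4,\ldots$) ferromagnets. For
large $q$ its phase transition is of first order, and the wired measure
percolates at the critical point. The free measure is expected not to
percolate there in dimension two and higher, whatever the order of the
transition.

Berger \cite{Be} proved this for interactions that decay like $\|x\|^{-s}$
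with $d<s<2d$. His renormalization needs many direct bonds between
neighboring large cubes, and so it stops at $s=2d$. In one dimension the
behavior does change there: for $s=2$, both the percolation density and the
Ising magnetization jump at the critical point \cite{AN,ACCN}.

\subsection{The model: definitions and known results}
We write $\|x\|$ for the maximum norm and $e_1,\ldots,e_d$ for the unit
vectors.

\begin{definition}
An {\em interaction} is a function $J:\Z^d\to[0,\infty)$ such that
$J(0)=0$, $J(x)=J(-x)$, $|J|:=\sum_xJ(x)<\infty$, and the support of $J$
generates $\Z^d$. A {\em coordinate reflection} is a map that changes the
sign of one coordinate.
\end{definition}

Let $\beta>0$, let $q\geq1$, and let $\Lambda\subset\Z^d$ be finite. The
free measure $\phi_\Lambda$ gives a set $\omega$ of bonds in $\Lambda$ a
probability proportional to
\[
q^{k(\omega)}\prod_{\{x,y\}\in\omega}\big(e^{\beta J(x-y)}-1\big),
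\]
where $k(\omega)$ is the number of clusters. These measures satisfy the FKG
inequality and are stochastically increasing in $\Lambda$, $\beta$ and $J$
(see \cite{ACCN,Gr}). Their limit as $\Lambda\uparrow\Z^d$ is the {\em free
measure} $\phi$. Put
\[
\theta=\theta(\beta,J)=\phi(0\leftrightarrow\infty),\qquad
\tau(x)=\phi(0\leftrightarrow x),\qquad
\beta_c=\inf\{\beta:\theta(\beta,J)>0\}.
\]
Comparison with independent percolation gives $\beta_c>0$, and it gives
$\beta_c<\infty$ for $d\geq2$.

Apart from Berger's theorem, the following is known about $\theta(\beta_c)$
for $d\geq3$.
\begin{itemize}
\item For $q=1$ and nearest-neighbor bonds, $\theta(\beta_c)=0$ was proved
in 2026 through an inequality conjectured by Kozma and Nitzan \cite{KN}.
See \cite{Go} for an account and \cite{WY} for another proof. Pei \cite{Pe}
treats long-range percolation with fast decay. Jiang, Lang and Sun
\cite{JLS} extended the Kozma--Nitzan inequality to all $q\geq1$, and
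suggested that it may be useful for the question of critical percolation.
\item For $1<q<2$ and nearest-neighbor bonds, the preprint \cite{RC} shows
that the critical wired measure does not percolate.
\item For integer $q\geq2$ and {\em reflection positive} $J$,
$\theta(\beta_c)=0$ follows from the infrared bound of Fr\"ohlich, Simon
and Spencer \cite{FSS} and Fr\"ohlich, Israel, Lieb and Simon \cite{FILS}.
This is one of the two steps in the proof by Aizenman, Duminil-Copin and
Sidoravicius \cite{ADS} that the Ising transition is continuous.
\end{itemize}

\subsection{Goals}
Reflection positivity is a fragile property. It holds for nearest-neighbor
interactions and for certain exact power laws, but it can be destroyed by
an arbitrarily small change in a few couplings. For the random cluster
measure with non-integer $q$ it fails even in the nearest-neighbor case
\cite{Bi}.

Our aim is to prove an infrared bound from monotonicity and symmetry alone,
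and to use it to remove the condition $s<2d$ from Berger's theorem when
$d\geq3$ and $q\geq2$.

\subsection{Critical behavior}
Let $J_N(x)=J(x){\bf 1}_{\{\|x\|\leq N\}}$. Our main result is:

\begin{theorem}\label{main}
Let $d\geq3$, let $q\geq2$ be real, and let $J$ be an interaction that is
invariant under at least one coordinate reflection. Then
$\theta(\beta_c,J)=0$. Moreover, for every $\beta>0$,
\begin{equation}\label{limit}
\lim_{\beta'\uparrow\beta,\ N\to\infty}\theta(\beta',J_N)=\theta(\beta,J).
\end{equation}
\end{theorem}

Thus $\theta$ is left-continuous at every temperature, and a percolating
model has a percolating truncation at the same temperature. In Section 6 of
\cite{Be}, Berger asked whether these two phenomena, no percolation at
criticality and survival under truncation, persist for independent
percolation with $s\geq2d$. Theorem \ref{main} answers the random cluster
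versions of both questions for $q\geq2$, $d\geq3$ and symmetric $J$.

Theorem \ref{main} follows from an estimate that holds at all temperatures.

\begin{theorem}\label{twopoint}
Let $q\geq2$, let $J$ be an interaction, and set
\[
R(n)=\sum_{\|x\|\leq n}\big(\tau(x)-\theta^2\big).
\]
All terms of this sum are nonnegative, and for every $n\geq1$:
\\(I) If $d\geq3$ and $J$ is invariant under all coordinate reflections,
then $R(n)\leq Cn^2$.
\\(II) If $d\geq3$ and $J$ is invariant under one coordinate reflection,
then $R(n)\leq Cn^{d-1/3}$.
\\(III) If $d\geq1$ and $\liminf_{\|x\|\to\infty}\|x\|^sJ(x)>0$ for some
$d<s<2d$, then $R(n)\leq Cn^{s-d}$.
\\The constant $C$ is uniform for $\beta$ in a compact subset of
$(0,\infty)$. In (I) and (II), the same constant works for $J_N$ for all
large $N$.
\end{theorem}

At $\beta_c$, part (I) is the inequality $\eta\geq0$ for the exponent of
the two-point function, in averaged form. Part (III) is a quantitative form
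of Berger's theorem for $q\geq2$. The same bound for critical independent
percolation is due to Hutchcroft \cite{Hu}.

\begin{corollary}\label{potts}
Under the assumptions of Theorem \ref{main}, the following hold at
$\beta_c$.
\\(A) For integer $q$, the free Potts state has no long-range order.
\\(B) The wired measure has an infinite cluster if and only if it differs
from the free measure.
\end{corollary}

\subsection{Attractive spin systems}
Theorem \ref{twopoint} is deduced from a general result. Let $S\subset\R$
be finite. A function $f:S^\Lambda\to[0,\infty)$ is {\em log-supermodular}
if
\[
f(\sigma\vee\sigma')f(\sigma\wedge\sigma')\geq f(\sigma)f(\sigma')
\qquad\text{for all }\sigma,\sigma'\in S^\Lambda.
\]

\begin{definition}\label{attr}
Let $K:\Z^d\to[0,\infty)$ be even. A probability measure $\mu$ on
$S^{\Z^d}$ is {\em $K$-attractive} if, for every finite $\Lambda$, the
function
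\[
\sigma\mapsto\mu_\Lambda(\sigma)
\exp\Big(-\sum_{\{x,y\}\subset\Lambda}K(x-y)\sigma_x\sigma_y\Big)
\]
is log-supermodular. Here $\mu_\Lambda$ is the marginal of $\mu$ on
$S^\Lambda$.
\end{definition}

In words, $\mu$ still satisfies the FKG lattice condition after the pair
interaction $K$ is taken out. No Markov property and no decay of the
remaining interaction are assumed.

Call a box {\em dyadic} if each of its side-lengths is a power of two, and
let $Q_L=[0,L-1]^d$. For a finite set $B$ put
\[
m_B=\frac1{|B|}\sum_{x\in B}\sigma_x,\qquad v(B)=\var(m_B),
\qquad v_\infty=\inf_{B\text{ dyadic}}v(B).
\]
Long-range order means that $v_\infty>0$.

\begin{theorem}\label{general}
Let $\mu$ be $K$-attractive and invariant under translations and under
$x\mapsto-x$. Let $\kappa>0$ and let $L$ be a power of two.
\\(I) If $d\geq3$, $K(e_i)\geq\kappa$ for all $i$, and $\mu$ is invariant
under all coordinate reflections, then
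\[
v(Q_L)-v_\infty\leq\kappa^{-1}L^{2-d}.
\]
(II) If $d\geq3$, $K(e_i)\geq\kappa$ for all $i$, and $\mu$ is invariant
under one coordinate reflection, then
\[
v(Q_L)-v_\infty\leq4(d+2)\kappa^{-1}L^{-1/3}.
\]
(III) If $K(x)\geq\kappa\|x\|^{-s}$ for all $x\neq0$, where $d<s<2d$, then
\[
v(Q_L)-v_\infty\leq C(d,s)\kappa^{-1}L^{s-2d}.
\]
\end{theorem}

The right-hand sides depend on $\mu$ only through $\kappa$. Hence, within
each of the three classes, a weak limit of measures without long-range
order has no long-range order.

The idea of the proof is as follows. In the classical argument for
reflection through sites, the two halves of a nearest-neighbor system are
independent given the spins on the mirror. In an attractive system they are
only positively correlated given these spins. This turns out to be enough,
provided that one reflects only increasing functions.

Section \ref{irproof} proves Theorem \ref{general} and makes no use of the
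random cluster model. Section \ref{rcm} proves the other results.

\section{The proof of the infrared bound}\label{irproof}

We use two classical facts. The first is the FKG inequality \cite{FKG}:
under a probability measure on $S^\Lambda$ with log-supermodular weights,
increasing functions have nonnegative covariance. The second follows from
the theorem of Ahlswede and Daykin \cite{AD}: summing a log-supermodular
function over some of its variables gives a log-supermodular function of
the others. Note also that nonnegative functions of one spin, the functions
$e^{c\sigma_x\sigma_y}$ with $c\geq0$, and products of log-supermodular
functions are log-supermodular.

Throughout this section $\mu$ is $K$-attractive and translation invariant.
If $\rho$ is a bijection of $\Z^d$ and $X$ is a function of the spins, we
write $X^\rho(\sigma)=X(\sigma\circ\rho)$. We need three lemmas. The first
one takes the place of reflection positivity.

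\begin{lemma}\label{mirror}
Let $\rho$ be an involution of $\Z^d$ that preserves $\mu$, and let $w>0$.
Let $A_1,\ldots,A_n$ be disjoint finite sets such that $\rho A_j=A_j$, and
such that $K(x-y)\geq w$ whenever $x\neq y$ lie in the same $A_j$. Put
\[
T=\sum_{j=1}^n\sum_{x\in A_j}\sigma_x.
\]
Then, for every increasing function $X$ of finitely many spins and every
$a\in\R$,
\[
\E(X-X^\rho)^2\leq\E(X+X^\rho-aT)^2+\frac{a^2n}{w}.
\]
\end{lemma}

The second lemma says that sums over parallel layers drift apart no faster
than a random walk.

\begin{lemma}\label{layers}
Let $\rho$ be a linear involution of $\Z^d$ that preserves $\mu$. Let $U$
be a finite set of fixed points of $\rho$, and let $e\neq0$ satisfy
$\rho e=-e$ and $K(e)\geq\kappa>0$. Put $M_t=\sum_{u\in U}\sigma_{u+te}$.
Then
\[
\E(M_t-M_0)^2\leq\frac{t|U|}{\kappa}\qquad\text{for }t=1,2,4,8,\ldots
\]
\end{lemma}

The third lemma is elementary.

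\begin{lemma}\label{boxes}
(A) If $B'$ is a translate of $B$ that is disjoint from $B$, then
\[
v(B)-v(B\cup B')=\tfrac14\E(m_B-m_{B'})^2.
\]
(B) If $A$ is a disjoint union of translates of $B$, then $v(A)\leq v(B)$.
In particular, $v(B_n)\to v_\infty$ along every sequence of dyadic boxes
whose side-lengths all tend to infinity.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mirror}]
Let $G_1,\ldots,G_n$ be independent centered Gaussian variables of variance
$1/w$, independent of $\sigma$, and let
\[
Y_j=\sum_{x\in A_j}\sigma_x+G_j,\qquad Y=(Y_1,\ldots,Y_n).
\]
Take a finite $\rho$-invariant set $\Lambda$ that contains the sets $A_j$
and the sites on which $X$ depends. Given $Y=y$, the law of the spins in
$\Lambda$ is proportional to
\begin{equation}\label{posterior}
\mu_\Lambda(\sigma)\prod_{j=1}^n
\exp\Big(-\frac w2\Big(y_j-\sum_{x\in A_j}\sigma_x\Big)^2\Big).
\end{equation}

This function is invariant under $\sigma\mapsto\sigma\circ\rho$, because
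$\mu_\Lambda$ is invariant and so is the sum over each $A_j$. Therefore
\begin{equation}\label{means}
\E[X|Y]=\E[X^\rho|Y].
\end{equation}

Now expand the squares in (\ref{posterior}). Besides functions of one spin,
we get one factor $e^{-w\sigma_x\sigma_{x'}}$ for each pair $\{x,x'\}$
inside a set $A_j$. Since $K(x-x')\geq w$ for such a pair, Definition
\ref{attr} shows that (\ref{posterior}) is log-supermodular. Both $X$ and
$X^\rho$ are increasing, so
\begin{equation}\label{poscor}
\cov(X,X^\rho|Y)\geq0.
\end{equation}

By (\ref{means}) and (\ref{poscor}),
\begin{eqnarray*}
\E\big[(X-X^\rho)^2\,\big|\,Y\big]&=&\var(X-X^\rho|Y)
\ \leq\ \var(X+X^\rho|Y)\\
&\leq&\E\Big[\Big(X+X^\rho-a\sum_jY_j\Big)^2\,\Big|\,Y\Big].
\end{eqnarray*}
Take expectations. Since $\sum_jY_j=T+\sum_jG_j$, and $\sum_jG_j$ is
centered, independent of $\sigma$ and of variance $n/w$, the lemma follows.
\end{proof}

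\begin{proof}[Proof of Lemma \ref{layers}]
Let $D(t)=\E(M_t-M_0)^2$. We first bound $D(1)$. The map
$x\mapsto\rho x+e$ is an involution that preserves $\mu$ and exchanges $u$
and $u+e$ for every $u\in U$. The pairs $\{u,u+e\}$ are disjoint, because
$u+e$ is not fixed by $\rho$. Apply Lemma \ref{mirror} to this involution
and these pairs, with $w=\kappa$, $X=M_1$ and $a=1$. The image of $X$ is
$M_0$, and $T=M_0+M_1$. We get
\begin{equation}\label{onestep}
D(1)\leq|U|/\kappa.
\end{equation}

Next, apply Lemma \ref{mirror} to $\rho$ itself and the singletons $\{u\}$,
$u\in U$, with $X=M_t$ and $a=2$. Now $X^\rho=M_{-t}$ and $T=M_0$. A
singleton contains no pair, so every $w$ is allowed, and we let
$w\to\infty$. This gives
\[
D(2t)=\E(M_t-M_{-t})^2\leq\E(M_t+M_{-t}-2M_0)^2.
\]
By the parallelogram law for $M_t-M_0$ and $M_{-t}-M_0$, the two sides of
this inequality add up to $4D(t)$. Hence
\begin{equation}\label{doubling}
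D(2t)\leq2D(t).
\end{equation}
The lemma follows from (\ref{onestep}) and (\ref{doubling}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{boxes}]
The variables $m_B$ and $m_{B'}$ have the same law, and $m_{B\cup B'}$ is
their average. So (A) is the parallelogram law. The first claim in (B) is
the triangle inequality in $L^2$. For the second claim, any given dyadic
box tiles $B_n$ once $n$ is large.
\end{proof}

We can now prove Theorem \ref{general}.

\begin{proof}[Proof of Theorem \ref{general}]
Let $B$ be a dyadic box whose side-length in direction $i$ is $t$. To
{\em double} $B$ in direction $i$ is to replace it by $B\cup B'$, where
$B'=B+te_i$. We call $v(B)-v(B\cup B')$ the {\em loss} of the doubling. By
Lemma \ref{boxes}(B), $v(B)-v_\infty$ is the sum of the losses along any
sequence of doublings that starts at $B$ and sends all side-lengths to
infinity.

Suppose that Lemma \ref{layers} applies to a set $U$ with $e=e_i$, and that
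$B$ is a disjoint union of translates of $U$. Then $m_{B'}-m_B$ is an
average of variables, each distributed as $(M_t-M_0)/|U|$. By Lemma
\ref{layers} and Lemma \ref{boxes}(A),
\begin{equation}\label{loss}
v(B)-v(B\cup B')\leq\frac{t}{4\kappa|U|}.
\end{equation}

(I): Let $\rho$ be the reflection of the $i$-th coordinate. Then
(\ref{loss}) holds with $U$ the projection of $B$ to the hyperplane
$x_i=0$. Pass from $Q_L$ to $Q_{2L}$ by doubling in the directions
$1,\ldots,d$ in turn. At step $i$ we have $t=L$ and $|U|=2^{i-1}L^{d-1}$,
so
\[
v(Q_L)-v(Q_{2L})\leq\sum_{i=1}^d\frac{L^{2-d}}{2^{i+1}\kappa}
\leq\frac{L^{2-d}}{2\kappa}.
\]
Sum this over $L,2L,4L,\ldots$, and use $2^{2-d}\leq1/2$.

(II): Say that $\mu$ is invariant under the reflection $\rho_1$ of the
first coordinate. For a doubling in direction $1$ we use (\ref{loss}) as in
(I). The measure is also invariant under $-\rho_1$, which fixes the first
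axis and sends $e_i$ to $-e_i$ for every $i\geq2$. So, for a doubling in a
direction $i\geq2$, (\ref{loss}) holds with $U$ the projection of $B$ to
the first axis.

Let $B_j$ be a box of side-length $8^j$ in direction $1$ and $4^j$ in the
other directions. To pass from $B_j$ to $B_{j+1}$ we double three times in
direction $1$ and twice in each other direction. In direction $1$ we have
$t\leq4\cdot8^j$ and, since $d\geq3$, $|U|\geq16^j$. Each such loss is at
most $2^{-j}/\kappa$. In the other directions we have $t\leq2\cdot4^j$ and
$|U|\geq8^j$. Each such loss is at most $2^{-j}/(2\kappa)$. Thus
$v(B_j)-v(B_{j+1})\leq(d+2)2^{-j}/\kappa$, and
\[
v(B_j)-v_\infty\leq2(d+2)2^{-j}/\kappa.
\]
Choose $j$ with $8^j\leq L<8^{j+1}$. Then $B_j$ tiles $Q_L$ and
$2^{-j}\leq2L^{-1/3}$. Lemma \ref{boxes}(B) gives (II).

(III): Consider one of the $d$ doublings that lead from $Q_L$ to $Q_{2L}$.
The point reflection through the center of $B\cup B'$ preserves $\mu$ and
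exchanges $B$ and $B'$. Apply Lemma \ref{mirror} to it with
\[
n=1,\quad A_1=B\cup B',\quad w=\kappa(2L)^{-s},\quad
X=\sum_{x\in B}\sigma_x,\quad a=1.
\]
Since $X+X^\rho=T$, we get $|B|^2\,\E(m_B-m_{B'})^2\leq(2L)^s/\kappa$. As
$|B|\geq L^d$,
\[
v(Q_L)-v(Q_{2L})\leq d\,2^{s-2}\kappa^{-1}L^{s-2d}.
\]
Summing over $L,2L,4L,\ldots$ gives (III).
\end{proof}

\section{Critical behavior of the free random cluster model}\label{rcm}

In this section $q\geq2$ is fixed. We begin with some standard properties
of the two-point function.

\begin{lemma}\label{standard}
(A) $\tau(x)=\sup_\Lambda\phi_\Lambda(0\leftrightarrow x)$.
\\(B) $\tau(x)\geq\theta^2$ for every $x$.
\\(C) $\tau(x)\to\theta^2$ as $\|x\|\to\infty$.
\end{lemma}

\begin{proof}
(A): Let $\Lambda_n\uparrow\Z^d$. We may couple configurations $\omega_n$
of law $\phi_{\Lambda_n}$ so that they increase to a configuration $\omega$
of law $\phi$. Two sites are connected in $\omega$ if and only if they are
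connected in $\omega_n$ for all large $n$.

(B): Gandolfi, Keane and Newman \cite{GKN} proved that a translation
invariant bond percolation on $\Z^d$ has at most one infinite cluster,
provided that the bonds with positive conditional probability of being
open, given all other bonds, connect $\Z^d$. This applies to $\phi$, since
a bond with $p=1-e^{-\beta J(x-y)}$ has conditional probability at least
$p/(p+q(1-p))$. By the FKG inequality,
$\tau(x)\geq\phi(0\leftrightarrow\infty,\,x\leftrightarrow\infty)
\geq\theta^2$.

(C): Let $A$ and $A'$ be decreasing events that depend on finitely many
bonds, all in $\Lambda$, and let $A'_x$ be the translate of $A'$ by $x$.
For large $\|x\|$, the measure $\phi$ dominates the product of
$\phi_\Lambda$ and $\phi_{\Lambda+x}$. Hence
\[
\phi(A)\phi(A')\leq\phi(A\cap A'_x)\leq\phi_\Lambda(A)\phi_\Lambda(A').
\]
Since $\Lambda$ can be taken arbitrarily large,
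$\phi(A\cap A'_x)\to\phi(A)\phi(A')$. By inclusion-exclusion and
approximation, the same holds for all events. So
$\phi(0\leftrightarrow\infty,\,x\leftrightarrow\infty)\to\theta^2$.
Finally, the probability that the cluster of $0$ is finite and contains $x$
tends to zero.
\end{proof}

Sample a configuration from $\phi$. Color each cluster, finite or not, red
with probability $1/q$ and blue otherwise, independently. Let $\sigma_x=1$
if $x$ is red and $\sigma_x=0$ if $x$ is blue, and let $\mu$ be the law of
$\sigma$. This measure is invariant under translations, under
$x\mapsto-x$, and under every coordinate reflection that preserves $J$.
Conditioning on the clusters gives
\begin{equation}\label{covtau}
\cov(\sigma_x,\sigma_y)=c_q\,\tau(x-y),\qquad c_q=\frac{q-1}{q^2}.
\end{equation}
The measure $\mu$ is a fuzzy Potts measure, and the FKG property of such
measures is known; see H\"aggstr\"om \cite{Ha}. We need to keep track of
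the pair interaction, so we give a proof. This is the only place where
$q\geq2$ is used.

\begin{lemma}\label{fuzzy}
The measure $\mu$ is $\beta J$-attractive. Moreover, given the spins at
finitely many other sites, $\sigma_x$ takes each of its two values with
probability at least $\delta=\big(1+(q-1)e^{\beta|J|}\big)^{-1}$.
\end{lemma}

\begin{proof}
In the coupling of Lemma \ref{standard}(A), the partition of a fixed finite
set into clusters is eventually constant. So $\mu$ is the weak limit of the
colorings of the measures $\phi_\Lambda$. Both claims pass to marginals and
to weak limits. For marginals in the first claim, use the
Ahlswede--Daykin theorem and the log-supermodularity of the factors
$e^{\beta J(x-y)\sigma_x\sigma_y}$. It is therefore enough to consider the
coloring of all of $\Lambda$ under $\phi_\Lambda$.

For $W\subset\Lambda$, let $E(W)$ be the set of bonds inside $W$. For
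$\omega\subset E(W)$, let $k_W(\omega)$ be the number of clusters of the
graph $(W,\omega)$. Put
\[
\pi(\omega)=\prod_{\{x,y\}\in\omega}\big(e^{\beta J(x-y)}-1\big),\qquad
Z_r(W)=\sum_{\omega\subset E(W)}\pi(\omega)\,r^{k_W(\omega)}.
\]
After the coloring, a red cluster has weight $1$ and a blue cluster has
weight $r=q-1\geq1$. So the probability that the set of red sites is $V$ is
proportional to $Z_1(V)Z_r(\Lambda\setminus V)$. The first factor is
\[
Z_1(V)=\exp\Big(\sum_{\{x,y\}\subset\Lambda}
\beta J(x-y)\sigma_x\sigma_y\Big).
\]
Taking complements preserves log-supermodularity, so it remains to show
that $W\mapsto Z_r(W)$ is log-supermodular. Write
\[
Z_r(W)=r^{|W|-|\Lambda|}\sum_{\omega\subset E(\Lambda)}
{\bf 1}_{\{\omega\subset E(W)\}}\,\pi(\omega)\,r^{k_\Lambda(\omega)}.
\]
The set of pairs $(W,\omega)$ with $\omega\subset E(W)$ is closed under
unions and intersections. The function
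$\pi(\omega)r^{k_\Lambda(\omega)}$ is log-supermodular, because $k_\Lambda$
is supermodular and $r\geq1$. Hence the summand is log-supermodular in the
pair $(W,\omega)$, and its sum over $\omega$ is log-supermodular in $W$.
This proves the first claim.

For the second claim, let $x\notin W$. Then
\[
1\leq\frac{Z_1(W\cup\{x\})}{Z_1(W)}\leq e^{\beta|J|},\qquad
r\leq\frac{Z_r(W\cup\{x\})}{Z_r(W)}\leq re^{\beta|J|}.
\]
The lower bounds come from the configurations in which $x$ is isolated. The
upper bounds hold because opening bonds at $x$ cannot increase the number
of clusters. So, given all other colors, the odds of red against blue at
$x$ lie between $e^{-\beta|J|}/r$ and $e^{\beta|J|}/r$.
\end{proof}

Parts (I) and (II) of Theorem \ref{general} require couplings along the
axes, while $J(e_i)$ may be zero. The next lemma obtains such couplings by
passing to a sublattice. If $J(e_i)>0$ for all $i$, one can take $\ell=1$
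and $\kappa=\beta\min_iJ(e_i)$.

\begin{lemma}\label{sublattice}
There are $\ell\geq1$ and $\kappa>0$ such that the law of
$(\sigma_{\ell x})_{x\in\Z^d}$ is $K$-attractive, where
$K(\pm e_i)=\kappa$ for all $i$ and $K=0$ elsewhere. The same $\ell$ and
$\kappa$ can be used for all $\beta$ in a compact subset of $(0,\infty)$,
both for $J$ and for $J_N$ with $N$ large.
\end{lemma}

\begin{proof}
For each $i$, take a shortest sequence of vectors in the support of $J$
whose sum is a positive multiple $a_ie_i$ of $e_i$. Since the sequence is
shortest and $J$ is even, no nonempty proper partial sum lies on the axis
$\Z e_i$. Let $\ell$ be a common multiple of $a_1,\ldots,a_d$ that exceeds
the norms of all these partial sums. Repeat the $i$-th sequence $\ell/a_i$
times and erase loops. This gives a self-avoiding path from $0$ to
$\ell e_i$ with no interior vertex in $\ell\Z^d$. Let $h$ be the largest
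length of these $d$ paths, and let $a\in(0,1)$ be a lower bound for
$\beta J$ on their steps.

The {\em odds ratio} of two binary variables with joint law $(p_{\xi\xi'})$
is $p_{11}p_{00}/(p_{10}p_{01})$. Their covariance is
$p_{11}p_{00}-p_{10}p_{01}$.

Let $\Lambda\subset\ell\Z^d$ be finite, and let $x$ and $y=x+\ell e_i$ be
in $\Lambda$. Condition on any values of the spins in
$\Lambda\setminus\{x,y\}$. In the rest of this paragraph all probabilities
refer to this conditional law. Let $x=x_0,\ldots,x_n=y$ be the translate of
the $i$-th path, and write $\xi_j=\sigma_{x_j}$. By Lemma \ref{fuzzy}, the
pair $(\xi_j,\xi_{j+1})$ has odds ratio at least $e^a$, and each of its
four values has probability at least $\delta^2$. So
\[
\cov(\xi_j,\xi_{j+1})\geq c:=a\delta^4.
\]
For $1\leq j<n$, the variables $\xi_0$ and $\xi_{j+1}$ have nonnegative
covariance given $\xi_j$, again by Lemma \ref{fuzzy}. Since $\xi_j$ is
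binary,
\begin{eqnarray*}
\cov(\xi_0,\xi_{j+1})
&\geq&\cov\big(\E[\xi_0|\xi_j],\E[\xi_{j+1}|\xi_j]\big)\\
&=&\frac{\cov(\xi_0,\xi_j)\cov(\xi_j,\xi_{j+1})}{\var(\xi_j)}
\ \geq\ c\,\cov(\xi_0,\xi_j).
\end{eqnarray*}
Therefore $\cov(\sigma_x,\sigma_y)\geq c^h$, and the odds ratio of
$(\sigma_x,\sigma_y)$ is at least $1+c^h$.

Every other pair of sites in $\Lambda$ has odds ratio at least $1$ given
the remaining spins in $\Lambda$. For a strictly positive function on
$\{0,1\}^\Lambda$, it is enough to check log-supermodularity on
configurations that differ at two sites. So the lemma holds with
$\kappa=\log(1+c^h)$. The constants depend only on $q$, on the paths, on a
lower bound for $\beta J$ on their finitely many steps, and on an upper
bound for $\beta|J|$. This gives the uniformity.
\end{proof}

We are now ready to prove Theorem \ref{twopoint}.

\begin{proof}[Proof of Theorem \ref{twopoint}]
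Let $g(x)=\tau(x)-\theta^2$. By Lemma \ref{standard}, $g$ is nonnegative
and tends to zero at infinity.

In cases (I) and (II), take $\ell$ from Lemma \ref{sublattice}. In case
(III), take $\ell$ so large that
$\inf_{x\neq0}\|x\|^sJ(\ell x)>0$, and use Lemma \ref{fuzzy}. In each case
the field $(\sigma_{\ell x})_{x\in\Z^d}$ satisfies the assumptions of the
corresponding part of Theorem \ref{general}. By (\ref{covtau}) and the
properties of $g$, this field has $v_\infty=c_q\theta^2$. Hence, for $L$ a
power of two,
\[
\var(m_{\ell Q_L})\leq c_q\theta^2+CL^{-\gamma},
\]
where $\ell Q_L=\{\ell x:x\in Q_L\}$, and $\gamma$ is $d-2$, $1/3$ or
$2d-s$ in the three cases.

The cube $Q_{\ell L}$ is a disjoint union of translates of $\ell Q_L$. By
Lemma \ref{boxes}(B) and (\ref{covtau}),
\[
c_q\sum_{x,y\in Q_{\ell L}}g(x-y)\leq C(\ell L)^{2d}L^{-\gamma}.
\]
Given $n$, choose $L$ with $2n\leq L<4n$. Each $z$ with $\|z\|\leq n$
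equals $x-y$ for at least $(\ell L/2)^d$ pairs $x,y\in Q_{\ell L}$. Since
$g\geq0$, we get $R(n)\leq C'n^{d-\gamma}$.

The uniformity of the constant follows from that of $\ell$ and $\kappa$.
Note that $J_N$ has the symmetries of $J$, and that its support generates
$\Z^d$ when $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\beta$. Let $\tau'$ be the two-point function for the parameters
$(\beta',J_N)$. By Theorem \ref{twopoint}(II), there is $C$ such that for
all $\beta'\in[\beta/2,\beta]$, all large $N$ and all $n$,
\begin{equation}\label{criterion}
\theta(\beta',J_N)^2\geq
\frac1{(2n+1)^d}\sum_{\|x\|\leq n}\tau'(x)-Cn^{-1/3}.
\end{equation}
Keep $n$ fixed, and let $\beta'\uparrow\beta$ and $N\to\infty$.
Probabilities in a finite volume are continuous in the parameters. So, by
Lemma \ref{standard}(A) and (B),
\[
\liminf\tau'(x)\geq\tau(x)\geq\theta(\beta,J)^2.
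\]
Then (\ref{criterion}) gives
$\liminf\theta(\beta',J_N)^2\geq\theta(\beta,J)^2-Cn^{-1/3}$. Since $n$ is
arbitrary and $\theta(\beta',J_N)\leq\theta(\beta,J)$, this proves
(\ref{limit}).

Now take $\beta=\beta_c$. For $\beta'<\beta_c$ we have
$\theta(\beta',J_N)\leq\theta(\beta',J)=0$. So (\ref{limit}) gives
$\theta(\beta_c,J)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{potts}]
(A): In the free Potts state, the spins at $0$ and $x$ agree with
probability $1/q+(1-1/q)\tau(x)$. By Theorem \ref{main} and Lemma
\ref{standard}(C), this tends to $1/q$.

(B): If the two measures coincide, then the wired one does not percolate,
by Theorem \ref{main}. Conversely, a wired measure with no infinite cluster
equals the free measure (see the appendix of \cite{ACCN}).
\end{proof}

\section{Remarks and problems}

Several parts of the argument have classical counterparts. The Gaussian
variables in Lemma \ref{mirror} are a form of the Hubbard--Stratonovich
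transformation. For a nearest-neighbor spin system the layers form a
reversible Markov chain, and (\ref{doubling}) is then an instance of Ball's
inequality of Markov type $2$ \cite{Ba}. The passage from a bound that is
uniform below $\beta_c$ to the free state at $\beta_c$ is the one used in
\cite{ADS}. The new point is that (\ref{onestep}) and (\ref{doubling}) need
only conditional positive correlation.

The results leave several cases open. First, symmetry enters through
(\ref{means}). The point reflection $x\mapsto-x$ is always available, but
it fixes only one site, and we could exploit it only for $s<2d$.

\begin{question}
Do Theorem \ref{main} and Theorem \ref{general}(I) hold without any
coordinate reflection?
\end{question}

Second, for $d=2$ the bound (\ref{loss}) is of the same order at every
scale, so the losses cannot be summed.

\begin{question}
Let $d=2$, $q>2$ and $J(x)\sim\|x\|^{-s}$ with $s\geq4$. Is
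$\theta(\beta_c,J)=0$?
\end{question}

Third, the proof of Lemma \ref{fuzzy} fails for $q<2$, because the blue
clusters then have weight less than one. Some condition on $q$ should be
needed in Theorem \ref{twopoint}(I), since for independent percolation
$\eta$ is predicted to be negative in dimensions $3$, $4$ and $5$.

\begin{question}
For $d=3$, is $2$ the smallest cluster weight for which Theorem
\ref{twopoint}(I) holds?
\end{question}

Finally, our bounds concern averages over boxes, whereas the bound of
\cite{FSS,FILS} holds for each Fourier mode. A Fourier mode is not an
increasing function of the spins, so Lemma \ref{mirror} does not apply to
it.

\begin{question}
Under the assumptions of Theorem \ref{general}(I), does the spectral
measure of $\mu$ have density at most $C\kappa^{-1}\|p\|^{-2}$ at every
frequency $p\neq0$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of
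two families of sets, their unions and intersections, {\em Z. Wahrsch.
Verw. Gebiete} {\bf 43} (1978), 183--185.

\bibitem{ACCN} M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman,
Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and
Potts models, {\em J. Stat. Phys.} {\bf 50} (1988), 1--40.

\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius, Random
currents and continuity of Ising model's spontaneous magnetization,
{\em Comm. Math. Phys.} {\bf 334} (2015), 719--742.

\bibitem{AN} M. Aizenman and C. M. Newman, Discontinuity of the percolation
density in one dimensional $1/|x-y|^2$ percolation models, {\em Comm. Math.
Phys.} {\bf 107} (1986), 611--647.

\bibitem{Ba} K. Ball, Markov chains, Riesz transforms and Lipschitz maps,
{\em Geom. Funct. Anal.} {\bf 2} (1992), 137--172.

\bibitem{Be} N. Berger, Transience, recurrence and critical behavior for
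long-range percolation, {\em Comm. Math. Phys.} {\bf 226} (2002), 531--558.

\bibitem{Bi} M. Biskup, Reflection positivity of the random-cluster measure
invalidated for noninteger $q$, {\em J. Stat. Phys.} {\bf 92} (1998),
369--375.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Correlation
inequalities on some partially ordered sets, {\em Comm. Math. Phys.}
{\bf 22} (1971), 89--103.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase
transitions and reflection positivity I, {\em Comm. Math. Phys.} {\bf 62}
(1978), 1--34.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds,
phase transitions and continuous symmetry breaking, {\em Comm. Math. Phys.}
{\bf 50} (1976), 79--95.

\bibitem{GKN} A. Gandolfi, M. S. Keane and C. M. Newman, Uniqueness of the
infinite component in a random graph with applications to percolation and
spin glasses, {\em Probab. Theory Related Fields} {\bf 92} (1992),
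511--527.

\bibitem{Go} J.-B. Gou\'er\'e, On the proof of the Kozma--Nitzan
conjecture, arXiv:2610.30063.

\bibitem{Gr} G. Grimmett, {\em The Random-Cluster Model}, Springer, 2006.

\bibitem{Ha} O. H\"aggstr\"om, Positive correlations in the fuzzy Potts
model, {\em Ann. Appl. Probab.} {\bf 9} (1999), 1149--1159.

\bibitem{Hu} T. Hutchcroft, Sharp hierarchical upper bounds on the critical
two-point function for long-range percolation on $\Z^d$, {\em J. Math.
Phys.} {\bf 63} (2022), 113301.

\bibitem{JLS} J. Jiang, S. Lang and Y. Sun, A connection inequality for the
random-cluster model, arXiv:2610.26419.

\bibitem{KN} G. Kozma and S. Nitzan, A reduction of the $\theta(p_c)=0$
problem to a conjectured inequality, arXiv:2401.12397.

\bibitem{Pe} Y. R. Pei, No infinite cluster at criticality for long-range
percolation with fast-decaying interactions, arXiv:2611.01490.

\bibitem{WY} W. Wu and S. Yang, A new proof for $\theta(p_c)=0$,
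arXiv:2612.32129.

\bibitem{RC} {\em Continuity of the phase transition for the random-cluster
model with $1<q<2$}, preprint, arXiv:2612.37386.

\end{thebibliography}

\end{document}
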